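\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,url}
\numberwithin{equation}{section}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\TT}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathfrak F}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Sb}{\overline S}
\newcommand{\good}{\mathrm{good}}
\DeclareMathOperator{\GL}{GL}
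\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title{Square-root nilpotence growth of Hecke operators on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any Shimura variety of Hodge type, at an odd prime $p$ of hyperspecial level, Hecke operators on mod-$p$ cusp forms of weight $k$ have nilpotence order $O(k^{1/2}\log^2k)$. For Siegel and Hilbert modular varieties the prime is arbitrary. As an application, we show that the mod-$p$ Hecke algebra of Hilbert modular forms over a totally real field of degree $d$ has Krull dimension exactly $2d$, for every $p$. It follows that the exponent $1/2$ cannot be lowered.
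\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Our aim is the following bound on the number of Hecke operators needed to kill an automorphic form modulo $p$.

\begin{thmA}[Square-Root Theorem; see also Theorem \ref{main}]\label{A}
Let $X$ be either
\begin{enumerate}
\item a Shimura variety of Hodge type with hyperspecial level at an odd prime $p$, or
\item a Siegel or Hilbert modular variety of level prime to $p$, where $p$ is any prime.
\end{enumerate}
Let $\Sb_k$ be the space of reductions modulo $p$ of cusp forms of weight $k$ on $X$. There are a constant $C$ and an ideal $J$ of finite index in the prime-to-$p$ Hecke algebra such that, for all $k\ge2$,
$$J^N\,\Sb_k=0\qquad\text{whenever } N\ge Ck^{1/2}(\log k)^2.$$
\end{thmA}

In particular, a fixed Hecke operator has nilpotence order $O(k^{1/2}\log^2k)$ on the part of $\Sb_k$ where it is nilpotent.

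The proof trades weight for level. By writing exponents in base $p$, we lift a mod-$p$ form of weight about $p^{2n}$ to a form in characteristic zero of weight only $O(n)$. A translate of this lift has principal level about $p^n$. We then prove a contraction theorem (Theorem \ref{contr}): at that level, every $O(p^n)$ operators from $J$ gain a factor of $p$ in the sup norm, after a small initial loss. For \'etale cohomology this is elementary. We transfer it to cusp forms by an Eichler--Shimura map whose denominators we control.

\smallskip
{\bf Motivating application:} Nicolas and Serre \cite{NS} found that the mod-$2$ Hecke algebra of level one is a power series ring in two variables, and that nilpotence orders there grow like the square root of the weight. For $p\ge5$, Bella\"iche--Khare \cite{BK} and Deo \cite{Deo} bounded the dimension of mod-$p$ Hecke algebras below by $2$, using the infinite fern. Medvedovsky \cite{Med}, following an idea of Bella\"iche, showed that a nilpotence bound $O(k^\alpha)$ with $\alpha<1$ also gives this dimension bound. She proved such a bound for recursion operators on a polynomial ring in one variable, which covers modular curves of genus zero. For $p=3$ she obtained $\alpha\approx0.815$ and reported computations pointing to $\alpha=1/2$.

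On a variety of dimension $d$, this nilpotence method can give at best the lower bound $d/\alpha$ for the Krull dimension. So the value of $\alpha$ now matters, and Theorem \ref{A} supplies the right one.

\begin{thmA}[See also Theorem \ref{hilb}]\label{B}
Let $F$ be a totally real field of degree $d$, let $p$ be any prime, and let $\nn$ be an ideal prime to $p$. The Hecke algebra of mod-$p$ Hilbert cusp forms of level $\nn$ and all parallel weights has Krull dimension exactly $2d$. If $\zeta_p+\zeta_p^{-1}\notin F$, or if $\nn$ is sufficiently divisible, then each of its local components has dimension $2d$.
\end{thmA}

The prime $p$ may be $2$ or ramified in $F$, and nothing is assumed about the residual Galois representation.

\smallskip
{\bf Earlier work:} The closest result is that of Truong \cite{Tru}. For odd $p$ and abstract $p$-adic automorphic forms for $\GL_2(\Q_p)$, filtered by level, he proves the nilpotence bound $O(p^{r/2})$ at level $p^r$. Conjugating the level subgroup to halve the exponent, and replacing the Fourier pairing by a bound on the socle, are both in his paper. Working with base-$p$ digits is taken from \cite{Med}. Pan \cite{Pan1} proved a qualitative uniform nilpotence statement for overconvergent forms on modular curves. The $p$-adic Eichler--Shimura map is due to Faltings \cite{Fal}, and its description through the flag variety to Pan \cite{Pan2} and Rodr\'iguez Camargo \cite{RC}. We know of no earlier sublinear bound in the weight on a Shimura variety of dimension greater than one.

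In characteristic zero, the dimension of big Hecke algebras over totally real fields has been approached through Gelfand--Kirillov dimension \cite{GN,BHHMS,Sor}; for $F=\Q$ and $p=2$ see \cite{OAI}. We use none of these results. The upper bound in Theorem \ref{B} is a standard kind of consequence of a theorem of Newton and Thorne \cite{NT}; the new part is the lower bound.

\smallskip
{\bf Structure of this document:} Section \ref{prelim} fixes notation. Section \ref{state} states the general form of the Square-Root Theorem and the contraction theorem, and section \ref{toy} illustrates their relation with powers of $\Delta$. Section \ref{app} derives Theorem \ref{B} and is not used afterwards. Section \ref{begin} reduces the Square-Root Theorem to the contraction theorem, which is proved in sections \ref{flag} and \ref{contrsec}. Section \ref{compl} records what remains open.

\section{Preliminaries}\label{prelim}

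We normalize $|p|=1/p$ on $\Cp$. Constants called $C$, and implied constants, depend only on the data fixed at the outset and may change from line to line.

\subsection{Shimura varieties and their forms}
Fix a Shimura datum with group $G$, embedded in the Siegel datum of a symplectic $\Q$-space $V$ of dimension $2g$. Fix a self-dual lattice in $V$, with completion $\Lambda$ at $p$. Fix a level $K^pK_p$, where $K_p$ stabilizes $\Lambda$ and $K^p$ lies in a principal congruence subgroup of level at least $3$ and prime to $p$. Let $X$ be the Shimura variety of this level and $d\ge1$ its dimension. We view $X$ over a finite extension $L$ of $\Q_p$ that splits $G$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\F$. Put
$$K(p^m)=\{\gamma\in G(\Q_p):(\gamma-1)\Lambda\subset p^m\Lambda\}.$$
Let $X_m$ be the Shimura variety of level $K^pK(p^m)$ over $\Cp$, and let $\Sh$ be the inverse limit over all levels.

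A point $y\in\Sh(\Cp)$ gives an abelian variety $A_y$ with $T_pA_y=\Lambda$. Let $\omega_y$ be the determinant of its space of invariant differentials. For $\gamma\in G(\A_f)$ there is a quasi-isogeny $A_y\to A_{y\gamma}$, under which $T_pA_{y\gamma}=\gamma_p\Lambda$. We use it to identify $\omega_y$ with $\omega_{y\gamma}$. The semi-abelian model of $A_y$ over $\OO_{\Cp}$ defines a norm $|\cdot|_y$ on $\omega_y$ and its powers. Since isogenies extend to these models,
\begin{equation}\label{norms}
p^a\Lambda\subset\gamma_p\Lambda\subset p^{-a}\Lambda\quad\Longrightarrow\quad p^{-ag}\,|\cdot|_y\le|\cdot|_{y\gamma}\le p^{ag}\,|\cdot|_y\ \text{ on }\omega_y.
\end{equation}

A \emph{form of weight $k$} is a section $\Phi$ of $\omega^k$ on the minimal compactification. It is a \emph{cusp form} if it vanishes on the boundary, which is no condition when $X$ is compact. We regard $\Phi$ as a function $y\mapsto\Phi(y)\in\omega_y^k$. Put $\|\Phi\|=\sup_y|\Phi(y)|_y$, and let $\|\Phi\|_\good$ be the supremum over those $y$ for which $A_y$ has good reduction. Let $S_k$ be the $\OO$-module of cusp forms $f$ of weight $k$ on $X$, defined over $L$, with $\|f\|\le1$.

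\begin{lemma}\label{fg}
There are Siegel modular forms $u_1,\dots,u_s$ over $\Z_p$, of positive weight and level prime to $p$, such that $\bigoplus_kS_k$ is a finitely generated module over $\OO[u_1,\dots,u_s]$.
\end{lemma}

\begin{proof}
Let $\mathcal A^*$ be the minimal compactification of the Siegel moduli scheme over $\Z_p$. It is projective, with $\omega$ ample \cite{FC}, so its graded ring is finite over some $\Z_p[u_1,\dots,u_s]$. The minimal compactification of $X$ is finite over $\mathcal A^*_L$. The normalization of $\mathcal A^*_\OO$ in it is finite over $\mathcal A^*_\OO$, and the sections of $\omega^k$ on this normalization are the forms of norm at most $1$. These make up a finitely generated module, and the cusp forms are a submodule.
\end{proof}

\subsection{Hecke operators}
Let $\TT=\Z[K^p\backslash G(\A_f^p)/K^p]$. It need not be commutative, and its ideals are understood to be two-sided. A double coset $h=\coprod_j\gamma_jK^p$ acts by $(h\Phi)(y)=\sum_j\Phi(y\gamma_j)$. By \eqref{norms} with $a=0$, this action preserves $S_k$.

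\subsection{Canonical points}\label{canon}
Let $q=p^r$.

\begin{defn}
A point $y\in\Sh(\Cp)$ is \emph{$q$-canonical} if $A_y$ has good reduction and there is $t\in G(\Q_p)$ with $\Lambda\subset t\Lambda\subset q^{-1}\Lambda$ such that, for every $i\ge0$, the isogeny $A_y\to A_{yt^i}$ reduces to the $q^i$-power Frobenius isogeny (that is, the reduction has the same kernel as Frobenius).
\end{defn}

If $y$ is $q$-canonical, then so is $y\gamma$ for $\gamma\in G(\A_f^p)$, with the same $t$.

In each case of Theorem \ref{A}, the variety $X$ has a standard normal model $\mathcal X$ over $\OO$ with reduced special fibre. We define $\Sb_k$ to be the image of $S_k$ in $H^0(\mathcal X_\F,\omega^k)$. In case (1), $\mathcal X$ is Kisin's smooth model \cite{Kis}, and we choose the embedding so that the reductive model of $G$ lies in $\mathrm{GSp}(\Lambda)$, as Zarhin's trick allows.

In the Hilbert case, $G$ is the subgroup of $\mathrm{Res}_{F/\Q}\GL_2$ with determinant in $\mathbb G_m$, and $\mathcal X$ is the Deligne--Pappas model. We use the following facts from \cite{Rap,DP,Chai}, for principal tame level and $L$ large. The model $\mathcal X$ has a projective toroidal compactification. Each connected component of this compactification has a normal, geometrically irreducible special fibre with dense ordinary locus. Hence a form on a component is integral, or zero modulo $\varpi$, exactly when its Fourier expansion at one cusp is.

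\begin{lemma}\label{dense}
In each case of Theorem \ref{A}, there is a $q$ for which the reductions of $q$-canonical points are Zariski dense in $\mathcal X_\F$.
\end{lemma}

\begin{proof}
In case (2) the ordinary locus is dense. The Serre--Tate lift of an ordinary point keeps its polarization and endomorphisms, and its $p$-divisible group is the product of a multiplicative and an \'etale part. Let $t$ act as $p^{-1}$ on the Tate module of the first and as $1$ on that of the second. Then $t\in G(\Q_p)$, and the lift is $p$-canonical.

In case (1) the $\mu$-ordinary locus is dense \cite{Wor}. By \cite[Proposition 2.5, Theorem 3.5]{SZ}, a $\mu$-ordinary point has a lift to $W(\overline\F_p)$ with the following description. Frobenius on the Dieudonn\'e module is $\varphi=(\sigma\mu)(p)\,\sigma$, and the Hodge filtration is defined by $\mu$. Here $\mu$ is a cocharacter, with weights $0$ and $1$, of a fixed maximal torus of $G_{\Z_p}$. Choose $r$ with $\sigma^r\mu=\mu$, and put $\nu=\sum_{j<r}\sigma^j\mu$. Then $\varphi^{ri}=\nu(p)^i\sigma^{ri}$.

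The element $\nu(p)$ commutes with $\varphi$ and $\mu$, and its eigenvalues divide $q=p^r$. So it defines an endomorphism of the lifted $p$-divisible group that divides $q$, and whose $i$th power reduces to a map with the same kernel as the $q^i$-power Frobenius. It fixes the crystalline tensors defining $G$. By the comparison theorem it fixes the \'etale ones, so it acts on $\Lambda$ as $t^{-1}$ for some $t\in G(\Q_p)$. This $t$ is as required.
\end{proof}

\section{The Square-Root Theorem}\label{state}

\subsection{Statements}
The general form of the theorem needs no integral model and no condition on $p$ or $K_p$.

\begin{thm}[Square-Root Theorem]\label{main}
Fix $X$ as in section \ref{prelim} and a power $q$ of $p$. There are an ideal $J\subset\TT$ of finite index and a constant $C$ with the following property. If $k\ge2$, $f\in S_k$, and $h\in J^N$ with $N\ge Ck^{1/2}(\log k)^2$, then $|(hf)(y)|_y<1$ at every $q$-canonical point $y$.
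\end{thm}

We deduce it from a statement in characteristic zero.

\begin{thm}[Contraction theorem]\label{contr}
There are integers $m_0,k_0$, a constant $C$, and an ideal $J_0\subset\TT$ of finite index with the following property. Let $m\ge m_0$, $k\ge k_0$ and $M\ge1$, and let $\Phi$ be a cusp form of weight $k$ on $X_m$. Then
$$\|h\Phi\|_\good\le p^{C(m+k)-M}\,\|\Phi\|\qquad\text{for all }h\in J_0^{\,4g^2Mp^m}.$$
\end{thm}

\subsection{Discussion}
\begin{enumerate}
\item {\bf Theorem \ref{main} implies Theorem \ref{A}.} By Lemma \ref{dense}, the reduction of $hf$ vanishes on a dense subset of the reduced scheme $\mathcal X_\F$.
\item {\bf Single operators.} For $T\in\TT$, some monic polynomial in $T$ lies in $J$. On a space where $T$ is nilpotent modulo $p$, this polynomial acts as a fixed power of $T$ times an invertible operator. This gives the bound stated after Theorem \ref{A}.
\item {\bf The exponent is optimal.} For a Hilbert modular variety, an exponent $\alpha<1/2$ would make the argument of section \ref{app} give a Hecke algebra of dimension at least $d/\alpha>2d$, against Lemma \ref{upper}.
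\item {\bf The role of the loss.} A lower bound on the valuations of eigenvalues would not suffice, because integral forms need not be integral combinations of eigenforms. What matters in Theorem \ref{contr} is that the initial loss has exponent linear in $m$, although the degree of $X_m$ is exponential in $m$.
\end{enumerate}

\section{A toy case}\label{toy}

We sketch the argument of section \ref{begin} for level one and $p=2,3$, where the mod-$p$ forms are the polynomials in $\Delta$. Let $k<p^{2n+1}$ have base-$p$ digits $k_0,\dots,k_{2n}$. Then
$$\Delta(z)^k\equiv\prod_{i=0}^{2n}\Delta(p^iz)^{k_i}\pmod p.$$
The right side has weight $O(n)$ and level $\Gamma_0(p^{2n})$. The substitution $z\mapsto z/p^n$ turns it into a form on $\Gamma(p^n)$. Each factor has norm at most $p^{O(n)}$, so the product has norm at most $p^{O(n^2)}$. By Theorem \ref{contr}, a product of $O(n^2p^n)$ operators from $J_0$ makes it divisible by $p$. With $n$ minimal, this number is $O(k^{1/2}\log^2k)$.

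\section{Application to mod-$p$ Hecke algebras of Hilbert modular forms}\label{app}

Let $F$, $d$, $p$, $\nn$ be as in Theorem \ref{B}. We identify $\overline\Q_p$ with $\mathbb C$ and enlarge $L$ when needed. For $k\ge3$, let $S_k(\nn)$ be the $\OO$-module of cusp forms for $\GL_2/F$ of parallel weight $k$ and level $K_1(\nn)$ whose Fourier coefficients $c(\fa,f)$ all lie in $\OO$. For primes $\fl\nmid p\nn$ it carries the operators $T_\fl$ and $D_\fl=(N\fl)^{k-1}\langle\fl\rangle$. Let $A$ be the inverse limit over $k'$ of the $\F$-algebras that they generate on $\bigoplus_{3\le k\le k'}S_k(\nn)/\varpi$.

Fix a local component $(A_\mm,\mm)$ of $A$, with residue field $\F$. Let $\Sb_{k,\mm}$ be the corresponding summand of $S_k(\nn)/\varpi$, and let $e_k$ be the least $e$ with $\mm^e\,\Sb_{k,\mm}=0$.

Let $\Sigma$ be the set of places dividing $p\nn\infty$. An eigenform $f$ has an irreducible representation $\rho_f:G_{F,\Sigma}\to\GL_2(\overline\Q_p)$, with trace $T_\fl$ and determinant $D_\fl$ at $\mathrm{Frob}_\fl$. Therefore $A_\mm$ is a quotient of the universal deformation ring $R$ of a two-dimensional residual determinant, and $R$ is noetherian \cite[\S3]{Che}. By Chebotarev's theorem, $\mm$ is generated by finitely many elements $T_\fl-a_\fl$ and $D_\fl-b_\fl$ with $a_\fl,b_\fl\in\F$, and the $\fl$ may be chosen outside any finite set.

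Let $B$ be the quaternion algebra over $F$ that is split at all finite places and at exactly $\delta\in\{0,1\}$ real places. Let $B_+^\times$ be its group of elements of totally positive norm.

\begin{defn}
The level $\nn$ is \emph{good} if no group $B_+^\times\cap\gamma K_1(\nn)\gamma^{-1}$, for $\gamma\in\GL_2(\A_{F,f})$, has an element of order $p$ modulo the centre.
\end{defn}

Such an element has eigenvalue ratio $\zeta_p$, so every level is good if $\zeta_p+\zeta_p^{-1}\notin F$. In general it generates one of finitely many CM extensions of $F$. If $\nn$ is divisible, for each of them, by a prime that is inert in it, then $\nn$ is good, because elements of $K_1(\nn)$ are triangular modulo $\nn$.

\begin{thm}\label{hilb}
We have $\dim A_\mm\le2d$, with equality for at least one $\mm$. If $\nn$ is good, then $\dim A_\mm=2d$ for every $\mm$, and for all large $k$ in some arithmetic progression
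$$k^{1/2}(\log k)^{-C}\ll e_k\ll k^{1/2}(\log k)^2.$$
\end{thm}

We prove four lemmas first.

\begin{lemma}\label{nil}
We have $e_k\ll k^{1/2}(\log k)^2$.
\end{lemma}

\begin{proof}
A form in $S_k(\nn)$ is a tuple of classical forms, one for each narrow ideal class. Each of them lives on a connected component of a Hilbert modular variety $X$ as in section \ref{canon}, and we extend it by zero. By the facts recalled there, it lies in $S_k$, and it dies in $\Sb_k$ exactly when its Fourier coefficients vanish modulo $\varpi$.

For almost all $\fl$, let $H_\fl\in\TT$ be the double coset of $\mathrm{diag}(\pi_\fl,\pi_\fl^{-1})\in\SL_2(F_\fl)$. It preserves connected components and acts on $S_k(\nn)$ as
$$H_\fl=N\fl\cdot T_\fl^2D_\fl^{-1}-N\fl-1.$$
By Theorem \ref{A} there is a monic polynomial $Q$ such that $Q(H_\fl)^N$ kills $S_k(\nn)/\varpi$ for $N\ge Ck^{1/2}(\log k)^2$.

The operator $D_\fl$ has finite order in $A_\mm$, so $D_\fl^{p^s}=b_\fl^{p^s}$ for some $s$. Then $Q(H_\fl)^{p^s}$ is a nonzero polynomial in $T_\fl$ over $\F$. It is therefore a fixed power of $T_\fl-a_\fl$ times a unit of $A_\mm$. Thus each of finitely many generators of $\mm$ has nilpotence order $O(k^{1/2}\log^2k)$ on $\Sb_{k,\mm}$.
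\end{proof}

\begin{lemma}\label{socle}
The subspace $\Sb_{k,\mm}[\mm]$ killed by $\mm$ has dimension $O((\log k)^C)$.
\end{lemma}

\begin{proof}
Let $f\in S_k(\nn)/\varpi$ be nonzero. It gives a nonzero section of $\omega^k$ on an irreducible component of the special fibre of a toroidal compactification. Intersecting with an ample class shows that its order along a fixed boundary divisor is $O(k)$. This order is the least value of $\Tr(\lambda\xi)$ over the indices $\xi$ of nonzero Fourier coefficients, for a fixed totally positive $\lambda$. Hence $c(\fa,f)\ne0$ for some $\fa$ with $N\fa\ll k^d$.

If $\mm f=0$, then $c(\fa\mathfrak b,f)$ is a multiple of $c(\fa,f)$ whenever $\fa\mid(p\nn)^\infty$ and $\mathfrak b$ is prime to $p\nn$. So we may take $\fa\mid(p\nn)^\infty$. There are $O((\log k)^C)$ such ideals of norm $O(k^d)$, and their coefficients embed $\Sb_{k,\mm}[\mm]$ in a space of that dimension.
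\end{proof}

\begin{lemma}\label{many}
If $\nn$ is good, then $\dim\Sb_{k,\mm}\gg k^d$ for all large $k$ in some arithmetic progression. For arbitrary $\nn$, there is an $\mm$ for which this bound holds for infinitely many $k$.
\end{lemma}

\begin{proof}
Suppose $\nn$ is good. Let $Y$ be the Shimura set or curve of $B$ of level $K_1(\nn)$, viewed as an orbifold with stabilizers taken modulo the centre. These have order prime to $p$. So if $W$ is a finite-dimensional smooth $\F$-representation of $\GL_2(\OO_F\otimes\Z_p)$ on which the global units in $K_1(\nn)$ act trivially, we can define
$$\chi(W)=\sum_i(-1)^{i+\delta}\dim H^i(Y,W)_\mm.$$
This is additive in $W$. If $W$ is the reduction of an $\OO$-lattice, then $\chi(W)$ is also the alternating sum of the ranks of the localized cohomology of that lattice.

Choose $k_1\ge3$ with $\Sb_{k_1,\mm}\ne0$, and let $k\equiv k_1\pmod{2(p-1)}$. Let $W_k=\bigotimes_{F\to L}\mathrm{Sym}^{k-2}\OO^2$. The units in $K_1(\nn)$ act trivially on $W_k$, since $S_{k_1}(\nn)\ne0$. As $k>2$, the rational cohomology of $W_k$, and of its twist by any representation of finite image, lies in degree $\delta$. The Eichler--Shimura and Jacquet--Langlands theorems give
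$$\chi(W_k/\varpi)=2^\delta\dim\Sb_{k,\mm}+O(1),$$
where the error is nonnegative and comes from Eisenstein classes when $F=\Q$.

Let $\Gamma=\GL_2(\OO_F/\sqrt{(p)})$, with centre $Z$, and put $W'=W_{k_1}\otimes\OO[\Gamma/Z]$. Rationally $W'$ contains $W_{k_1}$ as a summand, so $\chi(W'/\varpi)>0$. Every irreducible mod-$p$ representation factors through $\Gamma$, so we may compare Brauer characters on $\Gamma$.

The character of $W'$ vanishes off $Z$. That of $W_k$ is $O(k^{d-1})$ off $Z$, because a noncentral $p$-regular element has distinct eigenvalues in at least one factor. On $Z$ the two characters are proportional. Therefore
$$\chi(W_k/\varpi)=\frac{\chi(W'/\varpi)}{\operatorname{rank}W'}\,(k-1)^d+O(k^{d-1}),$$
which proves the first claim.

The argument also shows that each $\mm$ occurs in $H^*(Y,W)$ for one of finitely many irreducible $W$. Passing to a good multiple of $\nn$, we see that $A$ has finitely many components at any level. The second claim follows, because $S_k(\nn)$ has rank $\gg k^d$ for large even $k$.
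\end{proof}

\begin{lemma}\label{upper}
We have $\dim A_\mm\le2d$.
\end{lemma}

\begin{proof}
Write $k=k'+2(p-1)j$ with $0\le k'<2(p-1)$. In weight $k$, twist each $\rho_f$ by the $-(p-1)j$th power of the cyclotomic character. This changes nothing modulo $p$, and the twisted representations have only finitely many determinants. Let $\mathbf T$ be the image of $R$ in $\prod_k\End(S_k(\nn)_\mm)$ under the twisted action. It is reduced and $\OO$-flat, and it surjects onto $A_\mm$. So it suffices to show that each irreducible component $\mathcal Z$ of $\Spec\mathbf T$ has dimension at most $2d+1$. Eigenforms are Zariski dense in $\mathcal Z$, and hence the determinant is constant on $\mathcal Z$.

Suppose that $\mathcal Z$ contains an eigenform $f$ without complex multiplication. Since $\rho_f$ is irreducible, the tangent space of $\mathcal Z[1/p]$ at $f$ embeds in $H^1(G_{F,\Sigma},\ad^0\rho_f)$ \cite[\S4]{Che}. By \cite[Theorem B]{NT}, the Bloch--Kato group $H^1_f(F,\ad\rho_f)$ vanishes for every non-CM regular algebraic cusp form. So this tangent space embeds in
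$$\bigoplus_{v\mid p\nn}H^1(F_v,\ad^0\rho_f)/H^1_f(F_v,\ad^0\rho_f).$$
The local components of $f$ are generic. By local-global compatibility, $H^0(F_v,\ad^0\rho_f(1))=0$, and so $H^2(F_v,\ad^0\rho_f)=0$ (see \cite[\S1]{All}). The local Euler characteristic formula now gives the $v$th summand dimension $0$ for $v\nmid p$, and dimension $3[F_v:\Q_p]-[F_v:\Q_p]$ for $v\mid p$. The total is $2d$, so $\dim\mathcal Z\le2d+1$.

Otherwise, a dense set of points of $\mathcal Z$ is induced from characters of one quadratic extension $F'/F$, all with the same reduction; there are only finitely many choices for both. These points come from $\Spec\OO\llbracket\Gamma'\rrbracket$, where $\Gamma'$ is the maximal abelian pro-$p$ quotient of $G_{F',\Sigma}$. By class field theory $\Gamma'$ has rank at most $2d$. The map $R\to\OO\llbracket\Gamma'\rrbracket$ is finite, because the values of the universal character are roots of characteristic polynomials over $R$. Again $\dim\mathcal Z\le2d+1$.
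\end{proof}

\begin{proof}[Proof of Theorem \ref{hilb}]
Let $a=\dim A_\mm$. The dual of $\Sb_{k,\mm}$ is an $A_\mm/\mm^{e_k}$-module with $\dim\Sb_{k,\mm}[\mm]$ generators. For $\mm$ and $k$ as in Lemma \ref{many}, Lemma \ref{socle} and Hilbert--Samuel theory give
$$k^d\ll\dim\Sb_{k,\mm}\le\dim\Sb_{k,\mm}[\mm]\cdot\dim_\F A_\mm/\mm^{e_k}\ll(\log k)^C\,e_k^{\,a}.$$
By Lemma \ref{nil}, this forces $a\ge2d$. By Lemma \ref{upper}, $a=2d$. The same inequality then gives the lower bound on $e_k$.
\end{proof}

\begin{cor}
Suppose that $p$ is odd, that $\nn$ is good, and that the residual representation $\bar\rho$ of $\mm$ is absolutely irreducible with $H^2(G_{F,\Sigma},\ad^0\bar\rho)=0$. Then $A_\mm^{\rm red}\cong\F\llbracket x_1,\dots,x_{2d}\rrbracket$.
\end{cor}

\begin{proof}
The determinant is constant on $A_\mm^{\rm red}$. Since $\bar\rho$ is totally odd, the global Euler characteristic formula gives $\dim H^1(G_{F,\Sigma},\ad^0\bar\rho)=2d$. So $A_\mm^{\rm red}$ is a quotient of $\F\llbracket x_1,\dots,x_{2d}\rrbracket$ of dimension $2d$.
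\end{proof}

\section{The proof of the Square-Root Theorem begins}\label{begin}

\subsection{Overview of the proof}
\begin{enumerate}
\item {\bf Trade weight for level.} This reduces Theorem \ref{main} to Theorem \ref{contr} (section \ref{digits}).
\item {\bf Attach cohomology classes to cusp forms.} We do so by pulling back an extension from the flag variety, and we show that a form is small if its class is small (section \ref{flag}).
\item {\bf Make the class small.} Modulo $p$, the cohomology at level $p^m$ has a filtration with $O(p^m)$ steps, each killed by $J_0$ (section \ref{contrsec}).
\end{enumerate}

\subsection{Reduction to the contraction theorem}\label{digits}
We prove Theorem \ref{main}, assuming Theorem \ref{contr}. Increasing $m_0$, we may assume that $K(p^{m_0})\subset K_p$. Let $J$ be the intersection of $J_0$ with the annihilators of the finite modules $S_k/\varpi$ for $k<k_0$. It remains to treat $k\ge k_0$.

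By Lemma \ref{fg}, the module $\bigoplus_{k\ge k_0}S_k$ has finitely many homogeneous generators. By linearity we may assume that $f=f_0\prod_ju_j^{n_j}$, where $f_0$ is one of these generators and $n_j\le k$. Let $n\ge0$ be least with $k<q^{2n+1}$. Write $n_j=\sum_{i=0}^{2n}n_{ji}q^i$ in base $q$, and put $U_i=\prod_ju_j^{n_{ji}}$. Then
$$f=f_0\prod_{i=0}^{2n}U_i^{\,q^i},$$
and each $U_i$ is a Siegel form over $\Z_p$ of bounded weight $w_i$.

Let $y$ be $q$-canonical, with element $t$. No constant below depends on $y$ or $t$. For $z\in\Sh(\Cp)$ put
$$\Phi(z)=f_0(z)\prod_{i=0}^{2n}U_i(zt^i).$$
This is a cusp form of tame level $K^p$, whose weight $w$ satisfies $k_0\le w\ll n+1$. Let $|\cdot|'_z$ be the norm on $\omega_z^w$ that uses $|\cdot|_z$ on the factor containing $f_0(z)$ and $|\cdot|_{zt^i}$ on the factor containing $U_i(zt^i)$. Then $|\Phi(z)|'_z\le1$ for all $z$.

\smallskip
{\bf The reduction of $\Phi$.} Let $\bar A$ be the reduction of $A_y$. Then $A_{yt^i}$ reduces to the Frobenius twist $\bar A^{(q^i)}$, with the twisted polarization and level structure, and $\omega_{\bar A^{(q^i)}}=\omega_{\bar A}^{\,q^i}$. So the unit ball of $|\cdot|_y'$ reduces to $\omega_{\bar A}^{\,k}$. Since $U_i$ is defined over $\Z_p$, the element $U_i(yt^i)$ reduces to $U_i(\bar A)^{q^i}$. Thus $\Phi(y)$ and $f(y)$ have the same reduction.

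The same holds at $y\gamma$ for every $\gamma\in G(\A_f^p)$. The identifications at $y$ and $y\gamma$ agree, because Frobenius commutes with isogenies. Summing over cosets, we find that for every $h\in\TT$,
\begin{equation}\label{iff}
|(hf)(y)|_y<1\iff|(h\Phi)(y)|_y'<1.
\end{equation}

\smallskip
{\bf The level of $\Phi$.} For $0\le j\le n$ we have
\begin{equation}\label{sandwich}
q^n\Lambda\subset t^{-j}\Lambda\subset\Lambda\subset t^j\Lambda\subset q^{-n}\Lambda.
\end{equation}
Put $m=m_0+rn$ and let $\kappa\in K(p^m)$. By \eqref{sandwich}, $\kappa$ stabilizes $t^j\Lambda$ for all $|j|\le n$, and $t^n\kappa t^{-n}\in K(p^{m_0})$. Hence $t^n\kappa t^{-n}$ fixes $f_0$ and stabilizes $t^i\Lambda$ for $0\le i\le2n$, so it fixes $\Phi$. It follows that $\Psi(z)=\Phi(zt^{-n})$ is a cusp form on $X_m$.

\smallskip
{\bf The size of $\Phi$.} By \eqref{norms} and \eqref{sandwich}, the norms $|\cdot|'_z$ and $|\cdot|_{zt^n}$ on $\omega_z^w$ differ by a factor of at most $p^{grnw}\le p^{C(n+1)^2}$. In particular $\|\Psi\|\le p^{C(n+1)^2}$. We have $(h\Phi)(y)=(h\Psi)(yt^n)$, and $A_{yt^n}$ has good reduction. So Theorem \ref{contr} gives
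$$|(h\Phi)(y)|'_y\le p^{C'(n+1)^2-M}\qquad\text{for }h\in J^{4g^2Mp^m}.$$
Take $M$ to be the least integer greater than $C'(n+1)^2$. By \eqref{iff}, $|(hf)(y)|_y<1$. Finally
$$4g^2Mp^m\ll(n+1)^2q^n\ll k^{1/2}(\log k)^2.$$
This proves Theorem \ref{main}, given Theorem \ref{contr}. \qed

\section{Classes from the flag variety}\label{flag}

From now on, varieties over $\Cp$ are viewed as adic spaces, and Tate twists are trivialized. We write $\Oh$ and $\Oh^+$ for the completed structure sheaves on the pro-\'etale site \cite{Sch1}.

\subsection{The Hodge--Tate period map}
On $X_\infty=\varprojlim X_m$, the Hodge--Tate filtration $\operatorname{Lie}A\otimes\Oh\subset\Lambda\otimes\Oh$ defines a map $\pi$ to a flag variety $G/P$ of dimension $d$. Here $P$ is the stabilizer of a Lagrangian subspace $V_0\subset V_L$, and its unipotent radical is abelian. The map $\pi$ is $G(\Q_p)$-equivariant and invariant under prime-to-$p$ Hecke correspondences. It pulls back the bundles attached to representations of the Levi quotient of $P$ to automorphic vector bundles \cite[Theorem 2.1.3]{CS}. In particular $\pi^*\LL=\omega\otimes\Oh$, where $\LL$ is the inverse determinant of the tautological subbundle. The line bundle $\LL$ is ample.

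Choose a split reductive model $\GG$ of $G$ over $\OO$, and let $\FF$ be the corresponding smooth model of $G/P$. We extend $\LL$ equivariantly to $\FF$, and write $\KK$ for the canonical bundle of $\FF$. Choose $m_0\ge2$ so that
\begin{equation}\label{m0}
K(p^{m_0})\subset\ker\big(\GG(\OO)\to\GG(\OO/p)\big).
\end{equation}

Let $m\ge m_0$. A $\GG$-equivariant vector bundle $\mathcal W$ on $\FF$ pulls back to $X_\infty$ and descends to a locally free $\Oh^+$-module $\mathcal W^+$ on $X_m$. The functor $\mathcal W\mapsto\mathcal W^+$ is exact and respects tensor products, and its values are Hecke-equivariant. Each $\mathcal W^+/p^M$ is an \'etale sheaf, because a local basis modulo $p^M$ is fixed by an open subgroup of $K(p^m)$.

There is a constant $C$, independent of $m$, such that
\begin{equation}\label{compare}
p^C\omega^+\subset\LL^+\subset p^{-C}\omega^+,
\end{equation}
where $\omega^+$ is the unit ball for the norms $|\cdot|_y$. Indeed, for the Siegel variety, the map $\pi$ and the isomorphism $\pi^*\LL\cong\omega$ extend to the minimal compactification at infinite level \cite[Theorem III.3.18]{Sch3}. That space is quasi-compact, so the two lattices are commensurable there. Changing the integral model of the proper variety $G/P$ only changes $C$.

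\subsection{Two extension classes}
Choose $k_0$ so that, for $k\ge k_0$, the bundle $\KK\otimes\LL^k$ has no higher cohomology and
$$V_k=H^0(\FF,\KK\otimes\LL^k)$$
is nonzero. Its rank $r_k$ is $O(k^d)$. By Serre duality, $\LL^{-k}$ has cohomology only in degree $d$, where it is $V_k^\vee$. Likewise, by Kempf vanishing, $\KK$ has cohomology only in degree $d$, where it is $\OO$. The spectral sequence for equivariant Ext therefore gives
$$\Ext^d_\GG(\LL^k,V_k\otimes\OO_\FF)=\End_\GG(V_k),\qquad\Ext^d_\GG(\OO_\FF,\KK)=\OO.$$
Let $\eta_k$ and $c$ be the classes corresponding to the identity and to $1$. Composition with the evaluation map $\ev:V_k\otimes\OO_\FF\to\KK\otimes\LL^k$ corresponds to the trace on $\End(V_k)$. Hence
\begin{equation}\label{trace}
\ev\circ\,\eta_k=\pm\,r_k\,c,
\end{equation}
where $c$ is twisted by $\LL^k$.

Equivariant coherent sheaves on $\FF$ are representations of a parabolic subgroup of $\GG$ on finite $\OO$-modules. Each of these is a quotient of a representation on a free $\OO$-module, as $\OO$ is a discrete valuation ring. So our classes are represented by exact sequences of equivariant vector bundles, and they and the relation \eqref{trace} pull back to $X_m$. In particular we obtain a class $c\in H^d(X_m,\KK^+)$, compatible as $m$ varies.

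Let $\KK_X$ be the automorphic line bundle with $\KK^+[1/p]=\KK_X\otimes\Oh$. Let $\nu$ be the projection from the pro-\'etale to the \'etale site. Recall that $R^i\nu_*\Oh=\Omega^i$, compatibly with cup products \cite[Proposition 3.23]{Sch2}.

\begin{lemma}\label{KS}
The image of $c$ in $H^0(X_{m_0},\KK_X\otimes\Omega^d)$ vanishes nowhere.
\end{lemma}

\begin{proof}
We work with $p$ inverted. Let $\mathfrak u\subset\Hom(V_L/V_0,V_0)$ be the Lie algebra of the unipotent radical of $P$. It is the cotangent space of $G/P$, so $\KK$ corresponds to $\bigwedge^d\mathfrak u$. The Levi subgroup splits the sequence
$$0\to V_0\to V_L\to V_L/V_0\to0.$$
So the class of this sequence comes from a class $\epsilon\in H^1(P,\mathfrak u)$.

Let $\mathcal U$ be the automorphic bundle of $\mathfrak u$. The image of $\epsilon$ in $H^0(X_{m_0},\mathcal U\otimes\Omega^1)$ is a map $\theta$ from the tangent bundle to $\mathcal U$. Its composite with $\mathcal U\subset\Hom(\omega_{A^\vee},\operatorname{Lie}A)$ is the boundary map of the Hodge--Tate sequence.

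That boundary map is, up to sign, the Kodaira--Spencer map \cite{Fal,RC}. (The graded de Rham comparison of \cite{Sch1} resolves $\Lambda\otimes\Oh$ by the Higgs complex of the graded Gauss--Manin connection, and the same resolution of $\Oh$ identifies $R^1\nu_*\Oh$ with $\Omega^1$.) Since $X_{m_0}$ is unramified over the Siegel variety, $\theta$ is injective on fibres. Both bundles have rank $d$, so $\theta$ is an isomorphism.

The cup power $\epsilon^d\in H^d(P,\bigwedge^d\mathfrak u)=L\cdot c$ has image $\pm\,d!\det\theta$, which vanishes nowhere. So the same is true of $c$.
\end{proof}

\subsection{A form is small if its class is small}

\begin{lemma}\label{detect}
There is a constant $C$ with the following property. Let $m\ge m_0$ and $k\ge0$, and let $\Phi$ be a form of weight $k$ on $X_m$. If the class $\Phi\cup c\in H^d(X_m,\KK_X\otimes\omega^k\otimes\Oh)$ comes from $H^d(X_m,(\KK\otimes\LL^k)^+)$, then $\|\Phi\|_\good\le p^{C(m+k)}$.
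\end{lemma}

\begin{proof}
The good reduction locus of $X_{m_0}$ is quasi-compact. Cover it by finitely many affinoids $U$ with the following properties:
\begin{itemize}
\item the abelian scheme extends over $\OO^+(U)$;
\item $\omega$ and $\KK_X$ are trivial on $U$;
\item $U$ maps to a torus by a composite of rational embeddings and finite \'etale maps.
\end{itemize}
For such $U$, we have $H^d(U,\Oh)=\Omega^d(U)$, and the image of $H^d(U,\Oh^+)$ is bounded \cite[\S\S4--5]{Sch1}. Fix one $U$, and let $U_m$ be its preimage in $X_m$. Dividing by the $k$th power of a generator of $\omega$ costs a factor $p^{Ck}$, so we may assume that $\Phi$ is a function on $U_m$.

Let $\beta\in\OO^+(U_m)$. The class $\beta\Phi\cup c$ on $U_m$ is integral. Its trace along the finite \'etale map $U_m\to U$ is $\Tr(\beta\Phi)\cup c$, which is then integral too. By Lemma \ref{KS} and the boundedness above,
\begin{equation}\label{trbound}
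\sup_U|\Tr(\beta\Phi)|\le C\qquad\text{for all }\beta\in\OO^+(U_m),
\end{equation}
with $C$ independent of $m$.

We recover $\Phi$ from these traces by Fourier inversion. Let $H=A[p^m]^{2g}$, a finite locally free commutative group scheme over $\OO^+(U)$ of order $p^{4g^2m}$. A level structure is a point of $H$, so $U_m$ is open and closed in the generic fibre of $H$. Extend $\Phi$ by zero. The Cartier pairing between $H$ and $H^\vee$ is an element $\sum_i\beta_i\otimes\beta_i'$ of $\OO(H)\otimes\OO(H^\vee)$. So in each geometric fibre the Fourier transform
$$\widehat\Phi(\psi)=\sum_x\psi(x)\Phi(x)=\sum_i\Tr(\beta_i\Phi)\,\beta_i'(\psi)$$
is bounded by $C$, by \eqref{trbound}. Since
$$\Phi(x)=p^{-4g^2m}\sum_\psi\psi(x)^{-1}\widehat\Phi(\psi),$$
we get $|\Phi|\le Cp^{4g^2m}$ on $U_m$.
\end{proof}

\section{The contraction theorem}\label{contrsec}

Let $j:X_m\to X_m^*$ be the minimal compactification. For an \'etale sheaf $\mathcal F$ on $X_m$, put $H^i_c(X_m,\mathcal F)=H^i(X_m^*,j_!\mathcal F)$. Prime-to-$p$ Hecke correspondences are finite \'etale and extend to finite maps of the compactifications, respecting the boundary. So $\TT$ acts on $H^i_c$ of a Hecke-equivariant sheaf by pullback and trace, compatibly with long exact sequences. Define
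$$J_0=\text{the annihilator in $\TT$ of }H^d_c(X_{m_0},\F_p).$$
This ideal has finite index. Call an $\OO_{\Cp}$-module \emph{almost zero} if the maximal ideal of $\OO_{\Cp}$ kills it.

\begin{lemma}\label{kill}
Let $m\ge m_0$, $k\ge k_0$, $M\ge1$, and $\mathcal V=(V_k\otimes\OO_\FF)^+$. Then $J_0^{\,4g^2Mp^m}H^d_c(X_m,\mathcal V/p^M)$ is almost zero.
\end{lemma}

\begin{proof}
The group $\Gamma=K(p^{m_0})/K(p^m)$ is a subgroup of
$$(1+p^{m_0}\End\Lambda)/(1+p^m\End\Lambda).$$
The numerator is a uniform pro-$p$ group of dimension $4g^2$. So the graded ring of the $\F_p$-group algebra of this quotient, for the augmentation filtration, is generated by $4g^2$ commuting elements whose $p^{m-m_0}$th powers vanish \cite[Chapter 7]{DDMS}. Hence the augmentation ideal of $\F_p[\Gamma]$ has vanishing $4g^2p^m$th power.

Now $H^d_c(X_m,\F_p)$ is the cohomology of the local system $\F_p[\Gamma]$ on $X_{m_0}$. This local system has a Hecke-equivariant filtration with at most $4g^2p^m$ graded pieces, each a sum of copies of $\F_p$. Therefore $J_0^{\,4g^2p^m}$ kills $H^d_c(X_m,\F_p)$.

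The primitive comparison theorem \cite[Theorem 3.13]{Sch2} applies to constructible $\F_p$-sheaves on proper schemes over $\Cp$. For the sheaf $j_!\F_p$ on $X_m^*$, it says that the natural map
$$H^d_c(X_m,\F_p)\otimes\OO_{\Cp}/p\longrightarrow H^d_c(X_m,\OO^+/p)$$
has almost zero kernel and cokernel. So $J_0^{\,4g^2p^m}$ sends the target to an almost zero submodule.

Finally, filter $\mathcal V/p^M$ by powers of $p$. By \eqref{m0}, each of the $M$ graded pieces is Hecke-equivariantly isomorphic to $(\OO^+/p)^{r_k}$. The lemma follows from the long exact sequences.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contr}]
By \eqref{compare}, after scaling and at the cost of a factor $p^{Ck}$, it is enough to bound $\|h\Phi\|_\good$ when $\Phi$ is a section of $(\LL^k)^+$. Since $\Phi$ vanishes on the boundary, \eqref{compare} also shows that $\Phi$ is divisible by $p^M$ in $(\LL^k)^+$ on a punctured neighbourhood of the boundary. So it defines an element of $H^0_c(X_m,(\LL^k)^+/p^M)$.

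An exact sequence of equivariant bundles representing $\eta_k$ pulls back to an exact sequence of locally free $\Oh^+$-modules, which stays exact modulo $p^M$. Its connecting maps give a Hecke-equivariant, $\OO_{\Cp}$-linear map
$$\partial:H^0_c\big(X_m,(\LL^k)^+/p^M\big)\longrightarrow H^d_c(X_m,\mathcal V/p^M).$$
Let $h\in J_0^{\,4g^2Mp^m}$. By Lemma \ref{kill},
$$\partial(p\,h\Phi)=p\,h\,\partial(\Phi)=0.$$
Apply $\ev$ and forget supports. By \eqref{trace}, the class
$$p\,r_k\,(h\Phi)\cup c\in H^d\big(X_m,(\KK\otimes\LL^k)^+\big)$$
vanishes in cohomology with coefficients modulo $p^M$. So it is divisible by $p^M$.

Lemma \ref{detect} therefore applies to the form $p^{1-M}r_k\,h\Phi$, and gives
$$\|h\Phi\|_\good\le p^{C(m+k)+1-M}\,|r_k|^{-1}.$$
Since $|r_k|^{-1}\le r_k\ll k^d$, the theorem follows.
\end{proof}

This completes the proof of Theorem \ref{main}, and with it the proofs of Theorems \ref{A} and \ref{B}.

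\section{Complements}\label{compl}

\subsection{The logarithms}
The factor $(\log k)^2$ comes from section \ref{digits}, where the lift has $O(n)$ factors, each of norm at most $p^{O(n)}$. In level one with $p=2$ no logarithm is needed \cite{NS}. Our argument does not remove it in general.

\subsection{Dimensions for other groups}
Once Theorem \ref{A} is known, the inequality in the proof of Theorem \ref{hilb} applies on any of the varieties that it covers. Suppose that a local component of the unramified mod-$p$ Hecke algebra of $X$ is noetherian, and that for infinitely many $k$ it contains $\gg k^d$ independent forms of weight $k$ but only $k^{o(1)}$ independent eigenforms. Then its dimension is at least $2\dim X$.

For Siegel forms of genus $g$ this would give the lower bound $g(g+1)$. We have not proved the required bound on eigenforms: for $g>1$ the Hecke relations do not determine an eigenform from few Fourier coefficients, so the proof of Lemma \ref{socle} does not extend.

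\end{document}
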